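\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\oM}{\overline{M}}
\newcommand{\sD}{\mathsf{D}}
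\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\git}{/\!\!/}

\title{Projective moduli of $m$-stable curves in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Smyth's theory of $m$-stable curves from genus one to every genus. For each rational number $s>0$ we define $s$-semistable pointed reduced curves by a convexity condition on polar parts, which places no a priori restriction on the singularities. We prove that these curves have a projective good moduli space, polarized by $\psi-\delta_0-s\lambda$.

For $n\ge 2g$ this gives a finite chain of projective modular compactifications of $\mathcal M_{g,n}$, linked by wall-crossings and ending with a map to the GIT quotient of $n$ points in $\PP^{g-1}$. Semistable limits are found by contracting a subcurve, which is selected by minimizing a convex piecewise linear function.
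\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the moduli spaces of $m$-stable curves of \cite{Sm1,Sm2} from genus one to every genus. We prove that the resulting spaces are projective and that they are related to each other by modular wall-crossings.

We work over $\CC$ and fix $g,n\ge1$. A \emph{curve} is connected, reduced and projective, of arithmetic genus $g$. Following \cite{Sm3}, a \emph{modular compactification} of $\mathcal M_{g,n}$ is a proper open substack of the closure of $\mathcal M_{g,n}$ in the stack of all pointed curves.

In genus one there is a distinguished sequence of such compactifications. Smyth's $\cM_{1,n}(m)$ replaces genus one subcurves having at most $m$ special points by elliptic Gorenstein singularities, and it is polarized by $\psi-\delta_0-s\lambda$ for $m<s<m+1$. The subcurve to be contracted is the inside of a circle on the tropical curve \cite{RSW}. Bozlee \cite{Boz} generalized this contraction to ``mesas'' of any genus, and proposed using such contractions to find new compactifications of $\mathcal M_{g,n}$. For Gorenstein curves of genus one there are now complete classifications \cite{BKN,BDLP}.

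Much less is known in higher genus. Battistella \cite{Bat} constructed proper stacks of Gorenstein $m$-stable curves of genus two. Smyth \cite{Sm3} classified the \emph{stable} modular compactifications in every genus, but his construction does not give projectivity; see \cite{JP} for a case with $g=n=2$. The Hassett--Keel program gives projective spaces in every genus, with singularities of type $A_k$ for $k\le4$ \cite{AFS}. The recent spaces of Gori, Modin and Pernice \cite{GMP} allow $A_5$, and are not projective for $g\ge3$. Polishchuk \cite{Pol1,Pol2} obtained projective models with much worse singularities, as torus quotients of spaces of curves on which a prescribed divisor is nonspecial.

Two things make the problem harder when $g\ge2$. The singularities that should appear cannot be listed, so properness cannot be checked case by case. Moreover, the right subcurve to contract depends on Weierstrass points and other special divisors, which the tropical curve does not see.

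\medskip

We deal with both by reading stability off from $H^1(\OO)$. Definition \ref{def:ss} is the precise statement; here is a sketch. Contract the rational tails of a pointed curve $C$, and require that every component of the resulting curve $X$ contain one of its marked points $q_1,\dots,q_\ell$. Whenever $g$ polar parts $t_j^{-m}$ at these points form a basis of $H^1(X,\OO_X)$, record the total pole order used at each point. This is a vector in $\mathbb Z^\ell$. Then $C$ is \emph{$s$-semistable} if some convex combination $w$ of these vectors satisfies
\[
 w_j\le 1/s\ \text{ for all }j,\qquad \sum_{q_j\in Z}w_j\ge 1/s\ \text{ for all components $Z$ with }Z\cap X_{\rm sm}\cong\Aff^1 .
\]
In genus one, the first inequality says that the core has at least $s$ special points. The second says that an elliptic singularity has at most $s$ branches.

As usual, $\lambda$ is the Hodge class, $\psi$ is the sum of the cotangent classes, and $\delta_0$ is the class of curves with a rational tail.

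\begin{theorem}\label{thm:main}
For every rational $s>0$, the $s$-semistable curves form an open substack $\cM_{g,n}^{\,s}$, of finite type, of the stack of all pointed curves. It has a projective good moduli space $\oM_{g,n}^{\,s}$, on which $\psi-\delta_0-s\lambda$ is ample. Moreover:
\begin{enumerate}[(i)]
\item Outside a finite set of critical values of $s$, the stack $\cM_{g,n}^{\,s}$ is proper, Deligne--Mumford, and locally constant in $s$. At a critical value there are open immersions
\[
\cM_{g,n}^{\,s-\epsilon}\hookrightarrow\cM_{g,n}^{\,s}\hookleftarrow\cM_{g,n}^{\,s+\epsilon}.
\]
\item If $n\ge2g$ and $s\le n/g$, every smooth curve is $s$-semistable. So for noncritical $s<n/g$ the closure of $\mathcal M_{g,n}$ in $\cM_{g,n}^{\,s}$ is a modular compactification with projective coarse space. This closure changes at $s=\ell/g$ for each integer $2g\le\ell\le n$.
\item If $g=1$, $0\le m<n$ and $m<s<m+1$, the closure of $\mathcal M_{1,n}$ is Smyth's $\cM_{1,n}(m)$.
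\item For $s$ near $0$, the limit of a family of smooth curves is obtained from its Deligne--Mumford limit by contracting the components that are disjoint from the markings and from the rational tails.
\item If $n\ge g$, then $\oM_{g,n}^{\,n/g}\cong(\PP^{g-1})^n\git\mathrm{SL}_g$. For $s>n/g$ the stack is empty.
\end{enumerate}
\end{theorem}

We prove a version with more general weights in place of $1/s$, stated as Theorem \ref{thm:weights}. As the weights vary, every quasi-homogeneous curve singularity of positive genus with no transversal smooth branch occurs on a wall (Example \ref{ex:qh}). For $n=1$, the wall-crossings trade Weierstrass points for unibranch singularities (Example \ref{ex:n1}). Also for $n=1$, part (iv) describes Smyth's compactification contracting all unmarked components, which is therefore projective in every genus. Every smoothable singularity occurs on one of these spaces \cite[Corollary 1.15]{Sm3}.

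Our method is to parametrize the limits of a family by the radii of discs around the markings, and to show that the semistable limits are the minima of one convex function of these radii. Openness and the valuative criteria of \cite{AHLH} then follow from convexity. For projectivity, we turn the vector $w$ above into a section of the polarization.

Several ingredients have a history. Describing a curve by Laurent expansions is the Krichever correspondence \cite{Mum}, and its use for moduli of singular curves is due to Polishchuk. That semistable limits minimize the degree of a line bundle is a general principle of GIT, developed for stacks in \cite{Hei,HL}. Proving positivity from stability of the generic fiber goes back to \cite{CH}. The language of clusters is that of \cite{DDMM}.

\subsection{Future directions}

The markings are essential to our argument, and we say nothing about $n=0$. For $g\ge2$ the Deligne--Mumford space is not one of our spaces, since they do not allow unmarked components of positive genus. It would be interesting to find a larger family containing both. It would also be useful to have a modular resolution of the rational maps $\cM_{g,n}\dashrightarrow\cM_{g,n}^{\,s}$, as \cite{RSW} provides in genus one. The function $h$ of Section \ref{ssec:convex} indicates what data such a resolution must record.

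\section{Preliminaries on pointed curves}

\subsection{Polar parts}

Let $\cV_n$ be the stack of curves with $n$ distinct smooth markings. Let $\cU_n$ be the stack of curves $X$ with smooth markings $p_1,\dots,p_n$, \emph{which may coincide}, such that $\sum p_i$ is ample. Both are algebraic and locally of finite type \cite[Appendix B]{Sm3}.

A \emph{spoke} of $X$ is a component $Z$ with $Z\cap X_{\rm sm}\cong\Aff^1$. A \emph{standard coordinate} at a marking is any formal coordinate if the marking is not on a spoke, and an affine-linear coordinate vanishing at the marking if it is. For a formal coordinate $t$ and $m\ge1$, let $[t^{-m}]\in H^1(X,\OO_X)$ be the class of the polar part $t^{-m}$. Under Serre duality it sends a differential $\sum c_mt^{m-1}dt$ to $c_m$. Put $N=2g+2n$.

\begin{lemma}\label{lem:span}
Let $X$ be a geometric point of $\cU_n$, with standard coordinates $t_i$.
\begin{enumerate}[(i)]
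\item If $\{p_i\}_{i\in J}$ meets every component, the $[t_i^{-m}]$ with $i\in J$ and $m\le N$ span $H^1(X,\OO_X)$.
\item For $m>N$, the class $[t_i^{-m}]$ is a combination of $[t_i^{-1}],\dots,[t_i^{-N}]$. It is zero if $p_i$ is on a spoke.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta$ be the total $\delta$-invariant of $X$, and $g'$ the geometric genus of a component. There are at most $n$ components, so $g'+\delta\le g+n-1$. A section of $\omega_X$ has poles bounded by the conductor, which has degree at most $2\delta$. So it has fewer than $N$ zeros on any component where it is nonzero. On a spoke it is $f(t_i)\,dt_i$ with $f$ a polynomial, and thus $\deg f<N$. Both claims follow by duality.
\end{proof}

By (i) and Castelnuovo--Mumford regularity, a fixed multiple of $\sum p_i$ is very ample with vanishing $H^1$. Hence $\cU_n$ has finite type and affine diagonal.

For a Noetherian ring $B$, put $H_B=\prod_{j=1}^\ell B((t_j))$ and $H_B^+=\prod_{j=1}^\ell B[[t_j]]$. We recall the Krichever correspondence \cite{Mum,Pol1} in the form that we need.

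\begin{lemma}\label{lem:krichever}
Taking $A=\OO(X-\{q_j\})$ gives a bijection between
\begin{enumerate}[(a)]
\item families $X\in\cU_\ell(B)$ with disjoint markings $q_j$ and formal coordinates $t_j$ along them, and
\item $B$-subalgebras $A\subseteq H_B$ with $A\cap H_B^+=B$ and $H_B/(A+H_B^+)$ locally free of rank $g$.
\end{enumerate}
The quotient in (b) is $H^1(X,\OO_X)$.
\end{lemma}
\begin{proof}
A family gives such an algebra by the \v Cech complex, and is recovered as $\Proj\bigoplus F_mz^m$, where $F_m\subseteq A$ is the filtration by pole order.

Conversely, let $A$ be as in (b). For $m\gg0$, polar parts of order at most $m$ surject onto $H_B/(A+H_B^+)$. So $F_m$ is locally free, it commutes with base change, and $F_{m+1}/F_m=B^\ell$. Thus $\operatorname{gr}A$ agrees with $\prod B[t_j^{-1}]$ in large degrees, and is finitely generated. It follows that $X=\Proj\bigoplus F_mz^m$ is flat and projective, that $z=0$ is an ample divisor made of $\ell$ disjoint sections, and that the completions along these are the $B[[t_j]]$. The conditions in (b) persist under base change to a field, so the fibers are reduced and connected of genus $g$.
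\end{proof}

\subsection{Rational tails}

A \emph{rational tail} of $C\in\cV_n$ is a stable pointed genus zero subcurve attached to the rest of $C$ by a single node. Since $g\ge1$, the maximal rational tails are disjoint.

Pulling back the Fulton--MacPherson space \cite{FM} of the smooth locus along the markings gives a projective morphism $\cF_n\to\cU_n$. A point of $\cF_n$ is a curve $C\in\cV_n$ with a contraction $\tau:C\to X$ of some rational tails to smooth points, where $X\in\cU_n$. We call $X$ the \emph{trunk}. For $J\subseteq[n]$ with $|J|\ge2$, let $\delta_J$ be the boundary divisor of contracted tails carrying the markings $J$, and put $\delta_0=\sum\delta_J$. Let $\psi_i$ and $\psi_i^\circ$ be the cotangent lines at $p_i$ on $C$ and on $X$, and let $\lambda=\det H^1(X,\OO_X)^\vee$. We use the following standard facts.

\begin{enumerate}[(T1)]
\item A family in $\cU_n$ over an integral base, with generically distinct markings, lifts uniquely to $\cF_n$ if every diagonal $\Delta_J$ pulls back to a Cartier divisor.
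\item We have $\Delta_{\{i,k\}}=\sum_{J\ni i,k}\delta_J$ and $\psi_i=\psi_i^\circ+\sum_{J\ni i}\delta_J$.
\item For a partition $I_1,\dots,I_\ell$ of $[n]$, the intersection of the $\delta_{I_j}$ with $|I_j|\ge2$ is the product of $\cF_\ell$ and the corresponding spaces $\cM_{0,|I_j|+1}$. The class $\psi-\delta_0$ restricts to the sum of $\psi-\delta_0$ on $\cF_\ell$ and the ample classes $\psi-\delta$ on the other factors.
\item The map $\cF_n\to\cV_n$ is \'etale. Indeed $R\tau_*\OO_C=\OO_X$, so $\tau$ extends uniquely to every deformation of $C$. Locally on $X$, the deformations of $\tau$ are those of a degree one stable map to $\PP^1$, which the Fulton--MacPherson space represents.
\end{enumerate}

\subsection{Existence and positivity}

For a discrete valuation ring $R$ with uniformizer $\pi$, consider the two surfaces
\[
 \text{(ST)}\quad S=\Spec R[x,y]/(xy-\pi),\qquad\qquad (\Theta)\quad S=\Spec R[x],
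\]
where $\Gm$ acts on $x$ and $y$ with opposite weights $\pm1$. Let $S^\circ$ be the complement of the origin $\pi=x=y=0$, respectively $\pi=x=0$.

\begin{theorem}[{\cite[Theorem A, Propositions 3.17 and 3.41]{AHLH}}]\label{thm:ahlh}
Let $\mathcal M$ be an algebraic stack of finite type over $\CC$ with affine diagonal. Suppose that, after an extension of $R$, every $\Gm$-equivariant map $S^\circ\to\mathcal M$ extends equivariantly to $S$ in both cases, and every map $\Spec\operatorname{Frac}R\to\mathcal M$ extends to $\Spec R$. Then $\mathcal M$ has a proper good moduli space.
\end{theorem}

\begin{theorem}[{\cite[Theorem 0.4]{Keel}}]\label{thm:keel}
On the moduli space of stable pointed curves, $\psi_i$ is nef, and it is big on every subvariety of positive dimension that meets the interior.
\end{theorem}

\section{Semistable curves}

\begin{definition}
A \emph{weight system} $a$ assigns a rational number $a_I>0$ to each nonempty $I\subseteq[n]$, so that $a_{I\cup J}<a_I+a_J$ for disjoint $I$ and $J$. We write $a_i$ for $a_{\{i\}}$. The system is \emph{standard} if $a_I=c+\sum_{i\in I}b_i$ with $c>0$ and $b_i\ge0$. In that case we put
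\begin{equation}\label{eq:L}
 L_a=c(\psi-\delta_0)+\sum_ib_i\psi_i^\circ-\lambda=\sum_ia_i\psi_i^\circ+c\sum_J(|J|-1)\delta_J-\lambda .
\end{equation}
\end{definition}

Let $X$ be a geometric point of $\cU_n$. Let $q_1,\dots,q_\ell$ be its distinct marked points, with standard coordinates $t_j$. Let $I_j$ be the set of markings at $q_j$, and $I_Z$ the set of markings on a spoke $Z$. A \emph{polar basis} is a set $\beta$ of $g$ pairs $(j,m)$ such that the $[t_j^{-m}]$ form a basis of $H^1(X,\OO_X)$. Its \emph{weight} $w(\beta)\in\mathbb Z^\ell$ has coordinates $w(\beta)_j=\sum_{(j,m)\in\beta}m$. Define
\begin{align*}
 P(X)&=\operatorname{conv}\{w(\beta)\}+\sum_{q_j\text{ not on a spoke}}\RR_{\ge0}\,\mathbf e_j,\\
 Q_a(X)&=\Big\{w\in\RR^\ell\ \Big|\ w_j\le a_{I_j}\text{ for all }j,\quad \sum_{q_j\in Z}w_j\ge a_{I_Z}\text{ for all spokes }Z\Big\}.
\end{align*}
A change of standard coordinates rescales $t_j^{-m}$ and, away from spokes, adds poles of lower order. So $P(X)$ does not depend on the coordinates. By Lemma \ref{lem:span}(ii), bases with all $m\le N$ suffice to generate it. In particular only finitely many polyhedra $P(X)$ occur.

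\begin{definition}\label{def:ss}
A curve $X\in\cU_n$ is \emph{$a$-semistable} if $P(X)\cap Q_a(X)\neq\emptyset$. A curve $C\in\cV_n$ is \emph{$a$-semistable} if contracting its maximal rational tails gives an $a$-semistable point of $\cU_n$. We say \emph{$s$-semistable} when $a_I=1/s$ for all $I$.
\end{definition}

For $a_I=1/s$ we have $sL_a=\psi-\delta_0-s\lambda$. So the first assertion of Theorem \ref{thm:main} is a case of the following.

\begin{theorem}\label{thm:weights}
For every weight system $a$, the $a$-semistable curves form an open substack $\cM^a\subseteq\cV_n$ of finite type, with a proper good moduli space $\oM^a$. If $a$ is standard, a multiple of $L_a$ descends to an ample line bundle on $\oM^a$.
\end{theorem}

Call $\xi\in\RR^\ell$ \emph{admissible} if $\xi_j\ge0$ whenever $q_j$ is not on a spoke. For such $\xi$ put
\begin{equation}\label{eq:mu}
 \mu_X(\xi)=\sum_ja_{I_j}\xi_j-\sum_Z\kappa_Z\min\Big(0,\min_{q_j\in Z}\xi_j\Big)-\min_\beta\ang{w(\beta),\xi},
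\end{equation}
where $Z$ runs over the spokes and $\kappa_Z=\sum_{q_j\in Z}a_{I_j}-a_{I_Z}\ge0$.

\begin{lemma}\label{lem:HM}
The curve $X$ is $a$-semistable if and only if $\mu_X(\xi)\ge0$ for all admissible $\xi$.
\end{lemma}
\begin{proof}
The difference $\sup_{Q_a(X)}\ang{\cdot,\xi}-\inf_{P(X)}\ang{\cdot,\xi}$ equals $\mu_X(\xi)$ for admissible $\xi$, and is $+\infty$ otherwise. Two polyhedra are disjoint exactly when a linear form separates them strictly.
\end{proof}

\begin{lemma}\label{lem:Gm}
Suppose that $\Gm$ acts on $X\in\cU_n$, with weights $\xi_j$ on the tangent lines at the $q_j$. Let $\xi^+$ be the positive part of $\xi$. Then $\ang{\cdot,\xi}$ and $\ang{\cdot,\xi^+}$ are constant on each of $P(X)$ and $Q_a(X)$. If $X$ is $a$-semistable and $a$ is standard, then $\Gm$ acts trivially on $L_a$ at any point of $\cF_n$ over $X$.
\end{lemma}
\begin{proof}
If $\xi_j=0$, the action on the component of $q_j$ is trivial. Otherwise that component has normalization $\PP^1$, and its marked and singular points lie among the two fixed points. So it is a spoke whose only marked point is $q_j$, and $w_j=a_{I_j}$ on $Q_a(X)$.

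The class $[t_j^{-m}]$ has weight $m\xi_j$. So $\ang{w(\beta),\xi}$ is the sum of the weights of $H^1(X,\OO_X)$, and $\ang{w(\beta),\xi^+}$ is the sum of the positive ones. This proves the first claim. By (T3) and \eqref{eq:L}, the weight on $L_a$ is $\ang{w(\beta),\xi}-\sum a_{I_j}\xi_j$, which vanishes if the two polyhedra meet.
\end{proof}

\begin{example}\label{ex:n1}
Let $n=1$, so that $X$ is integral. Write $|H|$ for the sum of the gaps of a numerical semigroup $H$, and let $H_p$ be the Weierstrass semigroup of the marking. If $X$ is not a spoke, then $P(X)=[\,|H_p|,\infty)$. If $X$ is a spoke, it is rational with one unibranch singularity, with value semigroup $H'$ say, and $P(X)=[\,|H_p|,|H'|\,]$. So $X$ is $s$-semistable when $|H_p|\le1/s$ and, in the second case, $1/s\le|H'|$. As $1/s$ decreases past an integer, Weierstrass points with that gap sum leave the moduli problem and unibranch singularities with that gap sum enter it.
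\end{example}

\begin{example}\label{ex:qh}
Compactify a quasi-homogeneous singularity of positive genus with $n$ branches by adding a marked point at infinity on each branch. The result is a curve $X$ made of $n$ spokes, with a $\Gm$-action. All the classes $[t_j^{-m}]$ on a branch vanish exactly when it is smooth and transversal to the other branches. If there is no such branch, the average $w$ of the weights of all polar bases has positive coordinates. Then $X$ is semistable for any standard weight system with $a_j=w_j$.

For the $A_{2g}$ and $A_{2g+1}$ singularities and constant weights, the corresponding critical values are $s=1/g^2$ and $s=4/(g(g+1))$.
\end{example}

\section{Construction of the moduli space}

\subsection{Intuition and strategy}

Start with a family of smooth curves over a discrete valuation ring. Its limit in $\cU_n$ can be changed by blowing up a marking and then contracting all components that have lost their markings. This shrinks the disc of points that specialize to the marking. We will see that a limit is determined by these discs, and hence by a vector $r\in\RR^n$ of depths.

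Shrinking the discs contracts more of the tropical curve. We charge a cost $\varphi(r)$ for this, at the rate $a_I$ along an edge that leads to the markings $I$. In return the lattice $H^1(\OO)$ of the model shrinks, by an amount $\gamma(r)$. The best limit should minimize $\varphi-\gamma$.

\begin{example}
In genus one, $\gamma(r)=\min r_i$. Take $a_I=1/s$, and enlarge a circle around the core of the tropical curve. While the circle crosses $\ell$ edges and legs, $\varphi-\gamma$ changes at the rate $\ell/s-1$. So the minimum is at the first radius beyond which $\ell>s$. This is the circle of \cite{RSW}, and its inside is the support of a steep mesa in the sense of \cite{Boz}.
\end{example}

Let $\cM^a$ denote, for now, the set of points of $\cF_n$ with $a$-semistable trunk. We will check that
\begin{enumerate}[(i)]
\item $\varphi-\gamma$ is convex, and its minima are the semistable limits;
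\item $\cM^a$ is open in $\cV_n$, and semistable limits exist;
\item families over $S^\circ$ extend to $S$;
\item $L_a$ is ample.
\end{enumerate}
We then prove parts (i)--(v) of Theorem \ref{thm:main}.

\subsection{Reduction to the standard situation}\label{ssec:reduction}

Consider a family in $\cF_n$ over an integral base, and suppose that the markings of its generic trunk coincide according to a partition $I_1,\dots,I_\ell$. By (T3) it is glued from a family in $\cF_\ell$ and families of stable genus zero curves. Semistability of its fibers is the same as semistability in $\cF_\ell$ for the weights $a'_J=a_{\bigcup_{j\in J}I_j}$, which are standard if $a$ is. The genus zero families extend over a discrete valuation ring. They also extend from $S^\circ$ to $S$, because an invariant map from $S^\circ$ to a separated scheme factors through $\Spec R$. So in valuative arguments we may assume that the generic markings are distinct.

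A \emph{special point} of a model below is a node or a point on the closure of $\Xi$. A \emph{leaf} is a smooth rational component of the special fiber with at most one special point. Markings do not count as special.

\bigskip
\noindent\textbf{Standard Situation:}
\begin{enumerate}[(i)]
\item $R\supseteq\CC$ is a complete discrete valuation ring with algebraically closed residue field, fraction field $K$ and valuation $v$, with $v(\pi)=1$.
\item $X\in\cU_n(K)$ has distinct markings.
\item $Y$ is the normalization of $X$, and $\Xi\subset Y$ is the preimage of the singular locus. The components of $Y$ and the points of $\Xi$ are defined over $K$.
\item $\cY$ is a semistable model, without leaves, of the components of $Y$ that are not spokes. The points of $\Xi$ extend to disjoint sections of its smooth locus, and the markings specialize to points that are not special.
\end{enumerate}
\bigskip

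This can be arranged by extending $R$: take the stable model of each component with its markings and its points of $\Xi$, and contract leaves until none remain. We will make further finite extensions without comment, keeping the normalization of $v$.

The \emph{region} of a marking on a spoke is the affine line containing it, with an affine coordinate $u$. The region of any other marking is its residue disc in $\cY$, with a coordinate $u$ identifying the completed local ring with $R[[u]]$. We use one coordinate for each region, and put $u_i=u(p_i)$. Let $d_{ik}=v(u_i-u_k)$ if $p_i$ and $p_k$ have the same region, and $d_{ik}=-\infty$ otherwise. Define
\begin{align*}
\Pi&=\{r\in\RR^n\mid r_i\ge0\text{ unless $p_i$ is on a spoke}\},\\
\sD&=\{r\in\Pi\mid d_{ik}>r_i\text{ implies }r_k=r_i\},\\
\sD^\circ&=\{r\in\Pi\mid d_{ik}\ge r_i\text{ implies }r_k=r_i\}.
\end{align*}
Thus $r\in\sD$ when any two of the open discs $v(u-u_i)>r_i$ are equal or disjoint. Call $i$ \emph{free} if $r_i>0$ or $p_i$ is on a spoke of $X$. We prove the following in the appendix.

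\begin{proposition}\label{prop:models}
The extensions of $X$ to $\cU_n(R)$ correspond bijectively to the points $r\in\sD\cap\mathbb Z^n$. On the model $\cX_r$, the function $t_i=\pi^{-r_i}(u-u_i)$ is a formal coordinate along $p_i$. Its special fiber has the following properties.
\begin{enumerate}[(a)]
\item The markings $p_i$ and $p_k$ coincide if and only if $d_{ik}>r_i$.
\item If $i$ is free, the markings on the component of $p_i$ are those with $d_{ik}\ge r_i=r_k$. This component is a spoke if and only if there is no $k$ with $d_{ik}\ge r_i$ and $r_k>r_i$. In that case $t_i$ is an affine coordinate on it.
\item If $i$ is not free, the component of $p_i$ is the strict transform of its component in $\cY$, and it is not a spoke.
\end{enumerate}
\end{proposition}

\subsection{A convex function}\label{ssec:convex}

Assume that we are in the standard situation. A \emph{cluster} is a set of the form $J=\{k\mid d_{ik}\ge\rho\}$, for some $i$ and some real $\rho$, that has at least two elements. Its \emph{depth} is $\rho_J=\min_{i,k\in J}d_{ik}$. Two clusters are nested or disjoint. The \emph{children} of $J$ are the maximal clusters or singletons properly contained in it. Put
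\[
\kappa_J=\sum_{J'\text{ a child of }J}a_{J'}-a_J>0.
\]
For a cluster or singleton $I$, and $\xi\in\RR^I$, we have
\begin{equation}\label{eq:tree}
 \sum_{i\in I}a_i\xi_i-\sum_{J\subseteq I}\kappa_J\min_J\xi\ \ge\ a_I\min_I\xi,
\end{equation}
with equality exactly when $\xi$ is constant. Indeed, by induction the left side is at least $\sum_{J'}a_{J'}\min_{J'}\xi-\kappa_I\min_I\xi$, where $J'$ runs over the children of $I$, and the $a_{J'}$ are positive.

Fix a generator of $\det H^1(X,\OO_X)$. Let $\beta$ run over the polar bases of $X$ in the coordinates $u-u_i$, with pole orders at most $N$, and let $\det\beta\in K^*$ be the determinant. For $r\in\Pi$ define
\begin{gather*}
 \varphi(r)=\sum_ia_ir_i-\sum_J\kappa_J\min\Big(\rho_J,\min_Jr\Big),\qquad
 \gamma(r)=\min_\beta\big(v(\det\beta)+\ang{w(\beta),r}\big),\\
 h=\varphi-\gamma .
\end{gather*}
The function $h$ is convex and piecewise linear, with rational coefficients.

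For rational $r\in\sD$, let $\Lambda_r=H^1(\cX_r,\OO)$, a lattice in $H^1(X,\OO_X)$. By Lemma \ref{lem:span} and Nakayama's lemma, it is generated by the classes $[t_i^{-m}]=\pi^{mr_i}[(u-u_i)^{-m}]$ with $m\le N$. It suffices to use any set of markings meeting all components of the special fiber. So $\gamma(r)$ is the valuation of $\det\Lambda_r$, and the bases $\beta$ that attain the minimum are those that reduce to bases on the special fiber.

\begin{lemma}\label{lem:hat}
Let $r\in\Pi-\sD^\circ$ be rational. Then $h(\hat r)<h(r)$ for some rational $\hat r\in\sD^\circ$. If $r\in\sD$, the special fiber of $\cX_r$ is not semistable.
\end{lemma}
\begin{proof}
Choose $i$ with $r_i$ minimal, form the block $I=\{k\mid d_{ik}\ge r_i\}$, and put $\hat r=r_i$ on $I$. Remove $I$ and repeat. The blocks partition $[n]$ into clusters and singletons, $\hat r\in\sD^\circ$, and $\hat r\le r$.

The markings and clusters inside a block $I$ contribute $a_I\min_Ir$ to $\varphi(\hat r)$. By \eqref{eq:tree} they contribute at least this much to $\varphi(r)$, and strictly more for some block. Every other cluster is a union of blocks, and contributes equally to both. So $\varphi(\hat r)<\varphi(r)$. The chosen markings $i$ meet every component of the special fiber of $\cX_{\hat r}$, so their polar parts generate $\Lambda_{\hat r}$. As $\hat r_i=r_i$ for these markings, $\gamma(r)\le\gamma(\hat r)$. This proves the first claim.

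If $r\in\sD$, the same generators show that $\Lambda_r=\Lambda_{\hat r}$. So whenever $r_k>\hat r_k$, all polar classes at $p_k$ vanish on the special fiber of $\cX_r$. Choose such a $k$ with $r_k$ maximal. By Proposition \ref{prop:models}(b) it lies on a spoke $Z$, all of whose markings have $r>\hat r$. The sum of the coordinates on $Z$ is then zero on $P$ and positive on $Q_a$.
\end{proof}

\begin{proposition}\label{prop:min}
For rational $r\in\sD$, the special fiber of $\cX_r$ is $a$-semistable if and only if $r$ minimizes $h$ on $\Pi$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:hat} we may assume $r\in\sD^\circ$. Let $X_0$ be the special fiber, with marked points $q_j$ and sets $I_j$. By Proposition \ref{prop:models}, its spokes are the components carrying free markings, and the $t_i$ reduce to standard coordinates. Let $\xi\in\RR^n$ point into $\Pi$ at $r$, and put $\bar\xi_j=\min_{I_j}\xi$. Then $\bar\xi$ is admissible for $X_0$, and every admissible vector arises from a $\xi$ that is constant on each $I_j$.

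Markings in the same $I_j$ have the same coordinate on $X_0$. So the derivative of $\gamma$ in the direction $\xi$ is the minimum of $\ang{w(\beta),\bar\xi}$ over the polar bases of $X_0$.

To differentiate $\varphi$, we sort the clusters into three kinds.
\begin{enumerate}[(1)]
\item If $\min_Jr<\rho_J$, then $J$ is contained in some $I_j$, and all clusters inside $I_j$ are of this kind. The term of $J$ has derivative $-\kappa_J\min_J\xi$.
\item If $\min_Jr=\rho_J$, then $J=I_Z$ for a spoke $Z$ of $X_0$, and its children are the $I_j$ on $Z$. Its term has derivative $-\kappa_Z\min(0,\min_J\xi)$. Every spoke with $\kappa_Z\ne0$ arises this way.
\item If $\min_Jr>\rho_J$, the term of $J$ is locally constant.
\end{enumerate}
Now apply \eqref{eq:tree} to each $I_j$. We find that the derivative of $h$ in the direction $\xi$ is at least $\mu_{X_0}(\bar\xi)$, with equality if $\xi$ is constant on each $I_j$. Since $h$ is convex, the result follows from Lemma \ref{lem:HM}.
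\end{proof}

\begin{proposition}\label{prop:bounded}
For admissible $\xi$, the slope at infinity of $h$ in the direction $\xi$ is at most $\mu_X(\xi)$. The function $h$ is bounded below if and only if $X$ is $a$-semistable.
\end{proposition}
\begin{proof}
The slope at infinity is
\[
\sum_i a_i\xi_i-\sum_J\kappa_J\min\Big(0,\min_J\xi\Big)-\min_\beta\ang{w(\beta),\xi}.
\]
Only clusters on spokes contribute, and $\sum_{J\subseteq I_Z}\kappa_J=\kappa_Z$. This gives the first claim. With Lemma \ref{lem:HM}, it shows that $X$ is semistable if $h$ is bounded below.

Conversely, let $w\in Q_a(X)$ be a convex combination of the $w(\beta)$. Then $\gamma(r)\le\ang{w,r}+\text{const}$. By Lemma \ref{lem:hat}, it suffices to bound $\varphi(r)-\ang{w,r}$ below on $\sD^\circ$. This function is a sum over the regions.

A spoke with one marking contributes zero. Suppose that a spoke $Z$ has several markings and that $\min_{I_Z}r<\rho_{I_Z}$. Then $r$ has a constant value $\rho<\rho_{I_Z}$ on $I_Z$, and the contribution $(a_{I_Z}-\sum_{i\in I_Z}w_i)\rho$ is bounded below. In every other case the $r_i$ of the region have a fixed lower bound, and the contribution is at least $\sum(a_i-w_i)r_i$ minus a constant. This too is bounded below.
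\end{proof}

\subsection{Openness and existence of limits}

\begin{proposition}\label{prop:open}
The set $\cM^a$ is open in $\cF_n$, and $\cM^a\to\cV_n$ is an open immersion onto the locus of $a$-semistable curves. Every map $\Spec K\to\cM^a$ extends to $\Spec R$ after an extension of $R$.
\end{proposition}
\begin{proof}
Take a family in $\cU_n$ over an integral base. After a finite cover and shrinking, the coincidences among markings, the spokes, and the polar bases with pole orders at most $N$ are constant. So the semistable locus is constructible. If a model over $R$ has semistable special fiber, then $h$ has a minimum by Proposition \ref{prop:min}, so the generic fiber is semistable by Proposition \ref{prop:bounded}. Thus the locus is open.

A semistable trunk has no smooth rational component attached by a single node, since that would be a spoke on which all polar classes vanish. So at a point of $\cM^a$, the map $\tau$ contracts all maximal rational tails of $C$. Hence $\cM^a\to\cV_n$ is fully faithful on geometric points. By (T4) it is an open immersion.

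Finally, if $X$ is semistable, then $h$ is bounded below and attains its minimum at a rational point $r$. We have $r\in\sD^\circ$ by Lemma \ref{lem:hat}. The model $\cX_r$ has semistable special fiber, and it lifts to $\cF_n$ by properness.
\end{proof}

\subsection{Extension over the origin}

\begin{proposition}\label{prop:fill}
After an extension of $R$, every equivariant map $S^\circ\to\cM^a$ extends equivariantly to $S$. In case (ST), if the two given families over $R$ differ, then $\Gm$ acts nontrivially on the fiber over the origin.
\end{proposition}
\begin{proof}
Write $S=\Spec B$. Put $(z,z')=(x,y)$ in case (ST) and $(z,z')=(\pi,x)$ in case ($\Theta$). Over $B[1/zz']=K[x^{\pm1}]$ the trunk is constant with fiber $X$, which we may assume to be in the standard situation.

\emph{Step 1: a path of minima.} Along $z=0$ the trunk is a model $\cX_r$. In case (ST), along $z'=0$ it is a second model $\cX_{r'}$. In case ($\Theta$), apply Proposition \ref{prop:models} to the constant curve $X$ over $\overline K[[x]]$. There $d_{ik}=0$ for distinct markings on the same spoke, all other $d_{ik}$ with $i\neq k$ are $-\infty$, and the function $h$ is $\mu_X$. So the family along $z'=0$ is given by an admissible $r'\in\mathbb Z^n$ minimizing $\mu_X$. As $\mu_X$ is homogeneous, $\mu_X(r')=0$. In both cases
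\[
 t_i=\frac{u-u_i}{z^{r_i}z'^{\,r'_i}}
\]
is a formal coordinate along $p_i$ at the generic points of both divisors.

Put $r(\theta)=(1-\theta)r+\theta r'$ for $0\le\theta\le1$ in case (ST), and $r(\theta)=r+\theta r'$ for $\theta\ge0$ in case ($\Theta$). Every point of this path minimizes $h$. In the first case this holds by convexity. In the second it holds because the slope at infinity is at most $\mu_X(r')=0$. So the rational points of the path lie in $\sD^\circ$. Moreover, as $h$ is a sum of convex terms, $\gamma$ and each function $\min(\rho_J,\min_Jr)$ are affine along the path.

\emph{Step 2: choosing markings.} It follows that for each cluster $J$, either $\min_Jr(\theta)\ge\rho_J$ on the whole path, or $\min_Jr(\theta)<\rho_J$ on its whole interior. So for interior $\theta$, the markings of $\cX_{r(\theta)}$ coincide according to a fixed partition $I_1,\dots,I_\ell$. Both $r$ and $r'$ are constant on each $I_j$. For distinct $i,k\in I_j$ we have $d_{ik}>r_i(\theta)$ on the interior. Hence
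\begin{equation}\label{eq:position}
 t_i(p_k)=\frac{u_k-u_i}{z^{r_i}z'^{\,r'_i}}
\end{equation}
lies in $B$ and vanishes at the origin.

Choose one marking $q_j$ from each $I_j$. We claim that along each of the two divisors the $q_j$ are distinct and meet every component. For a model at an endpoint of the path, this follows from the previous paragraph and Proposition \ref{prop:models}. Consider the divisor $x=0$ in case ($\Theta$). Two markings coincide there only if they lie on one spoke with $r'_i<0$, and then they belong to the same $I_j$, as one sees by taking $\theta$ large. Two markings of the same $I_j$ lie on one component of $X$ and have $r'_i=r'_k\le0$. So they stay on one component, by Proposition \ref{prop:models}(b,c). This proves the claim.

\emph{Step 3: the curve.} For one interior $\theta$, choose a polar basis $\beta$ at the $q_j$ that attains $\gamma(r(\theta))$. Since $\gamma$ is affine on the path, $\beta$ attains it on the whole path. In case ($\Theta$) it therefore also minimizes $\ang{w(\beta),r'}$. So, in the coordinates $t_j$ at the $q_j$, it is a basis of $H^1(\OO)$ at the generic points of both divisors. As $B$ is normal, every $[t_j^{-m}]$ is a $B$-linear combination of $\beta$. Define
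\[
 A=\OO(X-\{q_j\})[x^{\pm1}]\cap H_B .
\]
Clearly $A\cap H_B^+=B$. Suppose that a polar part with coefficients in $B$ has class zero. It is then the polar part of a unique $f\in\OO(X-\{q_j\})[x^{\pm1}]$ with constant term zero at $q_1$. By Lemma \ref{lem:krichever} for the given family, $f$ has integral coefficients along both divisors, so $f\in A$. Hence $H_B/(A+H_B^+)$ is free with basis $\beta$.

Lemma \ref{lem:krichever} now gives an equivariant family over $S$. It agrees with the given trunk in codimension one, and hence over $S^\circ$, since $\cU_\ell$ has affine diagonal. For each interior rational $\theta$, the arc through the origin with $z'=\pi^\theta$ pulls this family back to $\cX_{r(\theta)}$.

\emph{Step 4: the remaining data.} For $k\in I_j$, formula \eqref{eq:position} defines a section of the smooth locus over the completion of $S$ at the origin. It agrees with $p_k$ along the arcs just described, which are Zariski dense. So $p_k$ extends over $S$. Near the origin, the ideal of a diagonal $\Delta_J$ with $J\subseteq I_j$ is generated by elements of $K$ times a single monomial in $z$ and $z'$. It is therefore principal. By (T1) the family lifts to $\cF_n$.

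The trunk over the origin is the special fiber of $\cX_{r(\theta)}$, so it is semistable. In case (ST), $\Gm$ acts on its coordinates with weights $\pm(r_j-r'_j)$, which proves the last claim.
\end{proof}

Propositions \ref{prop:open} and \ref{prop:fill}, together with Theorem \ref{thm:ahlh}, show that $\cM^a$ has a proper good moduli space $\oM^a$.

\subsection{Projectivity}

Assume now that $a$ is standard. The stabilizers of closed points are reductive, and by Lemma \ref{lem:Gm} their identity components act trivially on $L_a$. So a multiple of $L_a$ descends to $\oM^a$ \cite[Theorem 10.3]{Alp}.

Let $V\subseteq\oM^a$ be an integral closed subspace of positive dimension. The fiber of $\cM^a$ over the geometric generic point of $V$ has a unique closed point. Let $C$ be the corresponding curve, defined over a finite extension $F$ of $\CC(V)$, and let $X$ be its trunk. We enlarge $F$ as needed. Let $T$ be the normalization of $V$ in $F$.

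Say that a rational line bundle class on $\cF_n$ is \emph{effective for $C$} if a positive multiple of it has a nonzero element at $C$ that is integral on every extension of $C$ to $\cF_n(R)$, for every discrete valuation ring $R\supseteq\CC$ whose fraction field contains $F$. If $L_a$ is effective for $C$, then a multiple of $L_a$ has a nonzero section on $T$. Indeed, regularity along a prime divisor of $T$ can be checked on a semistable limit.

By (T3), the genus zero factors of $C$ contribute ample classes to $L_a$. These are effective for $C$, and have positive degree on any complete family in which those factors vary. So in the next three statements we may assume, as in Section \ref{ssec:reduction}, that $C=X$ has distinct markings.

\begin{lemma}\label{lem:interior}
The relative interiors of $P(X)$ and $Q_a(X)$ meet.
\end{lemma}
\begin{proof}
Otherwise some integral vector $\xi$ separates the two polyhedra and is not constant on their union \cite[Theorem 11.3]{Roc}. It is admissible and $\mu_X(\xi)=0$, so it minimizes the function $h=\mu_X$ of the constant curve over $\overline F[[x]]$. The model $\cX_\xi$ has semistable special fiber $X_0$. Rescaling $x$ gives a $\Gm$-action on $X_0$ with tangent weights $\pm\xi$. Since $X$ is closed in its fiber, $X_0\cong X$. By Lemma \ref{lem:Gm}, $\xi$ is constant on both polyhedra, and they meet. This is a contradiction.
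\end{proof}

A polar basis $\beta$ defines an element
\[
 \sigma_\beta=\bigwedge_{(i,m)\in\beta}[t_i^{-m}]\otimes\prod_i(dt_i)^{w(\beta)_i}
\]
of the line $\ang{w(\beta),\psi^\circ}-\lambda$ at $X$. It does not change when the $t_i$ are rescaled. It is integral on any model for which the $t_i$ are, up to scalars, formal coordinates.

\begin{proposition}\label{prop:effective}
The class $L_a$ is effective for $X$.
\end{proposition}
\begin{proof}
Each $\delta_J$ is effective. So are the following three kinds of classes.

(1) \emph{The class $\psi_i^\circ$, if $p_i$ is not on a spoke.} The normalization of the component of $p_i$, marked by $p_i$ and its points of $\Xi$, is a smooth stable pointed curve. By Theorem \ref{thm:keel}, a multiple of $\psi_i$ has a nonzero section on the closure of its moduli point. This gives an element that is integral on every stable model. By Proposition \ref{prop:models} it is integral on $\cX_r$, since $r_i\ge0$.

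(2) \emph{The class $\psi_i^\circ+\sum_{J\ni i,k}\delta_J$, if $p_i\ne p_k$ lie on one spoke.} The cotangent vector $du/(u_i-u_k)$ does not depend on the affine coordinate $u$. It has order $r_i-d_{ik}$ on $\cX_r$. By (T2), the sum of boundary divisors has order $\max(0,d_{ik}-r_i)$.

(3) \emph{The class $\ang{w,\psi^\circ}-\lambda$, for rational $w\in P(X)$.} By (1) it suffices to treat a vertex $w=w(\beta)$. A change of standard coordinates alters $\sigma_\beta$ by determinants whose weights are smaller at markings off the spokes and the same at the others. These vanish, because $w$ is a vertex. So $\sigma_\beta$ can be computed in the coordinates of any model $\cX_r$, and it is integral there.

Choose a rational $w$ in both relative interiors, and put $e_i=a_i-w_i$. Then $e_i=0$ if $p_i$ is alone on a spoke, and $e_i>0$ otherwise. For a spoke $Z$ with several markings,
\[
 \sum_{i\in I_Z}e_i<\kappa_Z=c(|I_Z|-1).
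\]
If the markings $J$ do not lie on one component of $X$, then $\delta_J$ meets no model of $X$, and we omit it. Formula \eqref{eq:L} becomes
\begin{equation}\label{eq:decomp}
\begin{split}
 L_a={}&\big(\ang{w,\psi^\circ}-\lambda\big)+\sum_{p_i\text{ not on a spoke}}e_i\psi_i^\circ\\
 &+\sum_Z\ \sum_{\substack{(i,k)\in I_Z^2\\ i\ne k}}\frac{e_i}{|I_Z|-1}\Big(\psi_i^\circ+\sum_{J\ni i,k}\delta_J\Big)+\sum_J(|J|-1)(c-\epsilon_J)\delta_J .
\end{split}
\end{equation}
Here $\epsilon_J=\sum_{i\in J}e_i/(|I_Z|-1)$ if $J\subseteq I_Z$ for a spoke $Z$, and $\epsilon_J=0$ otherwise. In all cases $\epsilon_J<c$. So every term is effective.
\end{proof}

\begin{proposition}\label{prop:positive}
If $\dim V=1$, then $L_a$ has positive degree on $V$.
\end{proposition}
\begin{proof}
Pass to a finite cover of $T$ and glue in semistable limits at finitely many points. We obtain a family $T\to\cM^a$. Suppose that $\deg L_a=0$. We will show that $X$ is defined over $\CC$, which is absurd.

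Every term of \eqref{eq:decomp} has degree zero. So no markings coincide in any trunk of the family, $\deg(\ang{w,\psi^\circ}-\lambda)=0$, and $\deg\psi_i^\circ=0$ unless $p_i$ is alone on a spoke of $X$.

Take a component of $Y$, other than a spoke with one marking. With its markings and its points of $\Xi$ it is a stable pointed curve. At each point of $T$, the model $\cY_r$ of the appendix is a semistable model of this pointed curve, with disjoint sections. It has the same cotangent lines at the markings as $\cX_r$, and it maps to the stable model. So $\psi_i^\circ$ is the sum of the stable class $\psi_i$ and an effective divisor on $T$. By Theorem \ref{thm:keel}, this divisor is zero and the pointed curve has constant moduli. After a further cover we may take it to be constant, and choose constant standard coordinates $t_i$ on it. These are formal coordinates along the markings over all of $T$. On a spoke with one marking, choose any standard coordinate.

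With these choices, every $\sigma_\beta$ is a regular section over $T$. So the affine function $w'\mapsto\deg(\ang{w',\psi^\circ}-\lambda)$ is nonnegative on $P(X)$. It vanishes at the relative interior point $w$, and hence on all of $P(X)$. Therefore no $\sigma_\beta$ has a zero.

Consider a Laurent monomial in the determinants $\det\beta$ that has total degree zero, and has total weight zero at each spoke with one marking. It is a regular function on $T$, so it is constant. After rescaling the coordinates on these spokes over $\overline F$, all ratios of the $\det\beta$ therefore lie in $\CC$. These are the Pl\"ucker coordinates of the map from polar parts to $H^1(X,\OO_X)$, so its kernel is defined over $\CC$.

Finally, $\OO(X-\{p_i\})$ consists of the functions on $Y-\{p_i\}$ that have polar part in this kernel and take equal values at points of $\Xi$ over the same singular point. Indeed, such a function differs from a function on $X-\{p_i\}$ by a locally constant one, which is constant because $X$ is connected. All of these data are defined over $\CC$. By Lemma \ref{lem:krichever}, so is $X$.
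\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
Only ampleness remains. We show by induction on $d=\dim V$ that $L_a^d\cdot V>0$. The case $d=1$ is Proposition \ref{prop:positive}. In general, Proposition \ref{prop:effective} gives a nonzero section of a multiple of $L_a$ on $T$. Its divisor $E$ is nonempty, since $L_a$ has positive degree on curves in $T$. So $L_a^d\cdot T$ is a positive multiple of $L_a^{d-1}\cdot E$, which is positive by induction because $T\to V$ is finite. The Nakai--Moishezon criterion for proper algebraic spaces \cite[Theorem 3.11]{Kol} completes the proof.
\end{proof}

\subsection{Varying $s$}

We now prove the remaining parts of Theorem \ref{thm:main}.

\begin{proof}[Proof of (i)]
Semistability of $X$ depends only on its \emph{type}: the sets $I_j$, the sets $I_Z$, and $P(X)$. There are finitely many types, and each is semistable for a closed interval of positive values of $s$. Call the endpoints of these intervals critical. This gives the local constancy and the open immersions.

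Suppose that $\Gm$ acts nontrivially on $X$. We may assume that $\xi^+\ne0$. By Lemma \ref{lem:Gm}, $X$ can be semistable only when $\sum\xi_j^+/s=\ang{w(\beta),\xi^+}$. So its interval is empty or a single point. For noncritical $s$, Proposition \ref{prop:fill} therefore shows that semistable limits are unique. The stack is then proper. Its diagonal is proper and affine, hence finite, so it is Deligne--Mumford.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $X$ be smooth with $\ell\ge2g$ distinct marked points. If the classes $[t_j^{-1}]$ for $j\in J$ span a space of dimension $k<g$, then $|J|\le2k$ by Clifford's theorem. Hence these $\ell$ classes span $H^1(X,\OO_X)$, and $(g/\ell)|J|\le\operatorname{rank}J$ for every $J$. By Edmonds' description of the base polytope of a matroid \cite{Edm}, the vector $(g/\ell,\dots,g/\ell)$ lies in $P(X)$. Every point of $P(X)$ has coordinate sum at least $g$. So $X$ is $s$-semistable exactly when $s\le\ell/g$.

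Taking $\ell=n$ gives the first claim. For the last, attach rational tails to $X$ to obtain a nodal curve with $n$ markings.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $\omega$ span $H^0(X,\omega_X)$. It has no zero at a smooth point of a component on which it is nonzero. Otherwise Riemann--Roch would give a function $f$ with a simple pole at that point, and $f\omega$ would be a second differential. So $P(X)$ is generated by the unit vectors $\mathbf e_j$ with $\omega(q_j)\ne0$. If there are $\ell'$ of these, then $X$ is semistable exactly when $\omega$ is nonzero on every spoke and
\[
 \#\{\text{spokes}\}\le s\le\ell'.
\]
In particular all critical values are integers.

The trunk of an $m$-stable curve is its minimal genus one subcurve. This has trivial dualizing sheaf, more than $m$ marked points, and at most $m$ spokes \cite{Sm1}. So $\cM_{1,n}(m)$ is an open substack of the closure of $\mathcal M_{1,n}$ in $\cM_{1,n}^{\,s}$. The former is proper and the latter is separated, so they are equal.
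\end{proof}

\begin{proof}[Proof of (iv)]
There are finitely many polyhedra $P(X)$, and they are bounded in the coordinates on spokes. So for small $s$, a trunk is semistable exactly when it has no spokes. For a smooth generic fiber, $\cY$ is the stable model with its rational tails contracted. The model with $r=0$ has no spokes, and is obtained by contracting the unmarked components of $\cY$. Lifting it to $\cF_n$ restores the tails.
\end{proof}

\begin{proof}[Proof of (v)]
Points of $P(X)$ have coordinate sum at least $g$, and points of $Q_a(X)$ have coordinate sum at most $n/s$. So the stack is empty for $s>n/g$. For $s=n/g$, a trunk is semistable exactly when its markings are distinct and $(g/n,\dots,g/n)$ is a convex combination of weights of bases made of simple poles. This says that the map $\bigoplus_iT_{p_i}X\to H^1(X,\OO_X)$ is surjective, and is semistable as a point of the Grassmannian for the torus $\Gm^n$ with its symmetric linearization. We obtain a morphism
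\[
\alpha:\cM_{g,n}^{\,n/g}\to\mathcal G=[\operatorname{Gr}^{ss}/\Gm^n].
\]
The good moduli space of $\mathcal G$ is $(\PP^{g-1})^n\git\mathrm{SL}_g$ by the Gelfand--MacPherson correspondence \cite{GM}.

The morphism $\alpha$ has a section $\iota$. Given a quotient of a sum of lines $\bigoplus N_i$, apply Lemma \ref{lem:krichever} to the subalgebra of $\prod\operatorname{Sym}N_i$ consisting of the constants, the kernel of the quotient, and everything of degree at least two. For a semistable family $X$, the associated graded algebra of $\OO(X-\{p_i\})$ under pole order is the algebra of $\iota\alpha(X)$. So the Rees construction gives a morphism
\[
[\Aff^1/\Gm]\times\cM_{g,n}^{\,n/g}\to\cM_{g,n}^{\,n/g}
\]
which is the identity at $1$ and $\iota\alpha$ at $0$. Any map from its source to an algebraic space factors through the second projection. Hence $\iota\alpha$ induces the identity on the good moduli space, and $\alpha$ induces an isomorphism.
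\end{proof}

\section{Appendix: Models from discs}

Here we prove Proposition \ref{prop:models}. We first need to contract subcurves of any genus, in a family whose generic fiber may be singular.

\begin{lemma}\label{lem:contract}
Assume (i)--(iii) of the standard situation. Let $\cY'$ be a semistable model of $Y$. Let $q_1,\dots,q_\ell$ be disjoint sections of its smooth locus, which avoid the closure $\overline\Xi$ of $\Xi$ and meet every component of $Y$. Then there is a model $\cX\in\cU_\ell(R)$ of $X$ with a morphism $\cY'\to\cX$. This morphism contracts the components of the special fiber that contain no $q_j$, and it is an isomorphism away from these components and $\overline\Xi$.
\end{lemma}
\begin{proof}
Choose formal coordinates $t_j$ along the $q_j$, and put $A=\OO(X-\{q_j\})\cap H_R$. Then $A\cap H_R^+=R$. Sections of $\omega_X$ have poles only on $\Xi$, so their expansions in the $t_j$ have bounded coefficients. Hence the image of $H_R$ in $H^1(X,\OO_X)$ is a lattice. We claim that the kernel is $A+H_R^+$.

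Let $f\in\OO(X-\{q_j\})$ have integral polar parts. On each component of $Y$, let $f_0$ be the constant term of $f$ at one of the $q_j$. Then $f-f_0$ is regular on the model of that component, away from the $q_j$. If it were not, some $\pi^k(f-f_0)$ with $k>0$ would reduce to a nonzero function on the special fiber, having no poles and vanishing at a point. This is impossible, as that fiber is reduced and connected. Evaluating $f$ on $\Xi$, and using that $X$ is connected, we see that the constants $f_0$ agree modulo $R$. So $f-f_0\in A$ for any one of them, which proves the claim.

Lemma \ref{lem:krichever} now gives $\cX$. The sections of $\OO(m\sum q_j)$ that come from $A$ have no base point on $\cY'$ for $m\gg0$. They define a morphism $\cY'\to\cX$ contracting the stated components.

The same construction for the components of $Y$ gives a normal model $\cX^\nu$, with ring $A^\nu\supseteq A$. By Zariski's main theorem, $\cY'\to\cX^\nu$ is an isomorphism away from the contracted components. The elements of $A^\nu$ that lie in the conductor of $X$ form an ideal contained in $A$. Its quotient is flat over $R$, so its zero locus is the closure of $\Xi$. Thus $\cX^\nu\to\cX$ is an isomorphism away from that closure.
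\end{proof}

We will also use a standard fact about surfaces. If a semistable model maps birationally to another model, its fiber over a smooth point of the special fiber is either a point or a tree of rational curves attached by a single node.

\begin{proof}[Proof of Proposition \ref{prop:models}]
\emph{Every model has coordinates of the stated form.} Let $\cX\in\cU_n(R)$ be a model, and let $o$ be the specialization of $p_i$. Suppose first that $p_i$ is not on a spoke. After extending $R$, choose a semistable model of its component that dominates both $\cY$ and the normalization of $\cX$. Its fiber over $o$ is a point or a rational tree, and it avoids $\overline\Xi$. If some component of this tree survived in $\cY$, one that is farthest from the root would be a leaf of $\cY$. So the whole fiber is contracted in $\cY$, and $\cX\dashrightarrow\cY$ is a morphism near $o$.

Therefore, near $o$, the divisor of $u-u_i$ is $p_i$ plus $r_i$ times the special fiber, with $r_i\ge0$. On a spoke the same holds with $r_i\in\mathbb Z$, since $u-u_i$ has no zero or pole other than $p_i$ and the point of $\Xi$. In either case $t_i=\pi^{-r_i}(u-u_i)$ is a formal coordinate. The sections through $o$ are those on which $v(t_i)>0$. This proves (a), and shows that $r\in\sD$.

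Choose one marking at each marked point of the special fiber. The algebra $A$ of Lemma \ref{lem:krichever} has $H_R/A$ flat, so it equals $A[1/\pi]\cap H_R$. Hence $r$ determines the model.

\emph{Every $r$ occurs.} Let $r\in\sD\cap\mathbb Z^n$. For each spoke, add to $\cY$ a copy of $\PP^1_R$ with coordinate $\pi^Mu$. Take $M$ so large that its markings specialize to $0$ and $r_i+M>0$. Then blow up the specializations of the markings repeatedly, until $\pi^{-r_i}(u-u_i)$ is a coordinate along $p_i$ for each $i$. The condition $r\in\sD$ says that no marking is pushed too deep by the blowups for another. We obtain a semistable model $\cY_r$. Lemma \ref{lem:contract}, applied with one marking for each marked point of the special fiber, gives $\cX_r$.

The leaves of $\cY_r$ are the exceptional curves on which no further point was blown up. In particular every leaf contains a marking. Let $Z$ be a marked component of the special fiber of $\cY_r$. Its nonspecial points map isomorphically to smooth points of $\cX_r$, and its points on $\overline\Xi$ map to singular points. Its nodes also map to singular points. Otherwise the fiber over the image would be a rational tree without markings and disjoint from $\overline\Xi$, and this tree would contain an unmarked leaf.

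So the image of $Z$ is a spoke exactly when $Z$ is a leaf. A free marking lies on an exceptional curve with coordinate $t_i$, and a point of this curve was blown up exactly when some $k$ has $d_{ik}\ge r_i$ and $r_k>r_i$. A marking that is not free lies on the strict transform of a component of the original model $\cY$, which is not a leaf. This proves (b) and (c).
\end{proof}

\end{document}
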